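\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\n}{{\bf n}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{{\bf H}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title{Nikishin ensembles are universal in the bulk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gaudin, Mehta and Dyson found that the sine kernel governs the local statistics of large random matrices. For orthogonal polynomial ensembles, this is now known to follow from a condition on the measure at a single point. We prove that the same condition suffices for the multiple orthogonal polynomial ensembles of Nikishin systems. The number of measures and the sequence of multi-indices are arbitrary, and no analyticity, regularity or Szeg\H{o} condition is imposed. As consequences we obtain convergence to the sine process and clock spacing of the zeros of the multiple orthogonal polynomials, almost everywhere on the absolutely continuous part of the first measure. The proof rests on a rigidity estimate which is uniform in the measures and in the multi-index.
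\end{abstract}

\maketitle

\noindent{\it A.M.S. Subject Classification.} Primary: 42C05, 60B20; Secondary: 41A21, 34B20.

\section{Introduction}

\subsection{Some history.}
In the early 1960s, M. Gaudin, M.L. Mehta and F.J. Dyson computed the local correlations of the eigenvalues of large random matrices, see \cite{Meh}. In the unitary case, the answer is expressed through
\[ S(u)=\frac{\sin \pi u}{\pi u}. \]
The principle that this function appears regardless of the details of the model is called bulk universality.

Let $\mu$ be a positive measure with compact infinite support in $\mathbb{R}$, and put $V(x_1,\ldots,x_N)=\prod_{i<k}(x_k-x_i)$. The probability measure proportional to $V^2\,d\mu^{\otimes N}$ is the {\it orthogonal polynomial ensemble} of $\mu$. Its correlation functions are determinants of the Christoffel--Darboux kernel
\[ K_N(x,y;\mu)=\sum_{k=0}^{N-1}p_k(x)p_k(y), \]
where the $p_k$ are the orthonormal polynomials. Universality thus becomes a question about scaling limits of $K_N$.

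The first general results required smooth or analytic weights \cite{PS}, \cite{DKMVZ}. D.S. Lubinsky \cite{Lub} showed that a continuous positive density near the point is enough if $\mu$ is regular in the sense of Stahl and Totik; see also \cite{Sim} and \cite{Tot}. A. Avila, Y. Last and B. Simon \cite{ALS} conjectured that, at almost every point where $\mu'>0$, no global hypothesis is needed. This was proved by B. Eichinger, M. Luki\'c and B. Simanek \cite{ELS} using canonical systems. Necessary and sufficient conditions were later found in \cite{ELW}.

\subsection{Multiple orthogonality and ensembles.}
Several random matrix models lead to polynomials which share their orthogonality conditions among several measures, see \cite{Kui}. The basic general class of such measures with a common support was introduced by E.M. Nikishin \cite{Nik}.

\subsubsection{Nikishin systems.}
Let $\Delta_0,\ldots,\Delta_m$ be compact real intervals with $\Delta_j\cap\Delta_{j+1}=\emptyset$. Let $\sigma_j$ be a finite positive measure with infinite support contained in $\Delta_j$. Write $\widehat{s}(z)=\int (z-x)^{-1}ds(x)$ and define
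\[ s_{j,j}=\sigma_j,\qquad ds_{j,k}=\widehat{s}_{j+1,k}\,d\sigma_j,\quad j<k. \]
Then $(s_{0,0},\ldots,s_{0,m})={\mathcal N}(\sigma_0,\ldots,\sigma_m)$ is the Nikishin system generated by these measures. For a non-zero multi-index $\n=(n_0,\ldots,n_m)\in\mathbb{Z}_+^{m+1}$, set $N=|\n|=n_0+\cdots+n_m$ and
\[ {\mathcal L}_\n=\Big\{p_0+\sum_{k=1}^m p_k\widehat{s}_{1,k}:\ p_k\in\mathbb{R}[x],\ \deg p_k<n_k\Big\}. \]
This space does not change if some of $\sigma_1,\ldots,\sigma_m$ are replaced by their negatives.

U. Fidalgo Prieto and G. L\'opez Lagomasino \cite[Theorem 1.1]{FL} proved that ${\mathcal L}_\n$ has dimension $N$ and that its non-zero elements have at most $N-1$ zeros on $\Delta_0$. Hence there is exactly one monic polynomial $Q_\n$ of degree $N$ which is orthogonal to ${\mathcal L}_\n$ in $L^2(\sigma_0)$. It is the type II multiple orthogonal polynomial of the system.

\subsubsection{Nikishin ensembles.}
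Take a basis $\ell_1,\ldots,\ell_N$ of ${\mathcal L}_\n$ and put $\Phi(x_1,\ldots,x_N)=\det(\ell_i(x_k))$. By the theorem just quoted, $V\Phi$ does not change sign on $\Delta_0^N$.

\begin{defi}
The {\bf Nikishin ensemble} of index $\n$ is the probability measure $Z^{-1}V\Phi\,d\sigma_0^{\otimes N}$, where $Z$ is the normalizing constant. Its {\bf kernel} is
\begin{equation}\label{kernel}
K_\n(x,y)=\frac{N}{Z}\int V(x,x_2,\ldots,x_N)\,\Phi(y,x_2,\ldots,x_N)\prod_{i=2}^N d\sigma_0(x_i).
\end{equation}
\end{defi}

Equivalently, $K_\n(x,y)=\sum_i P_i(x)\ell_i(y)$, where $P_1,\ldots,P_N$ are the polynomials of degree less than $N$ biorthogonal to the $\ell_i$. This is the Christoffel--Darboux kernel of multiple orthogonality. The correlation functions of the ensemble with respect to $\sigma_0$ are $\det(K_\n(x_i,x_k))$, see \cite{Kui}. For $m=0$ we recover $K_N(x,y;\sigma_0)$.

The global behavior of these objects is well understood. We mention the zero distribution of $Q_\n$ \cite{GRS}, \cite{FL}, strong asymptotics off the support \cite{Apt}, large deviations \cite{BLW}, central limit theorems \cite{DFK}, and weak limits of $K_\n(x,x)\,d\sigma_0(x)$ \cite{SVA}.

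Much less is known locally. The results on multiple orthogonal ensembles that we are aware of rely on explicit formulas or on Riemann--Hilbert analysis, and so on analytic weights. The closest ones are \cite{BGS}, on the Cauchy two-matrix model, and \cite{LVA}, on a Nikishin system of two measures. To our knowledge, it has remained open whether even Lubinsky's theorem extends to $m\geq1$. The methods available for $m=0$ do not apply directly, because $K_\n$ is not symmetric, has no evident extremal property, and is governed by transfer matrices of size $m+2$ instead of $2$.

\subsection{Statement of the main results.}
We settle this problem under a hypothesis on $\sigma_0$ at one point. Assume that $\xi\in\Delta_0$ satisfies
\begin{equation}\label{density}
\lim_{\varepsilon\to0+}\frac{\sigma_0([\xi,\xi+\varepsilon])}{\varepsilon}
=\lim_{\varepsilon\to0+}\frac{\sigma_0([\xi-\varepsilon,\xi])}{\varepsilon}=f\in(0,\infty).
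\end{equation}
By Lebesgue's theorem, this holds with $f=\sigma_0'(\xi)$ at almost every $\xi$ where $\sigma_0'(\xi)>0$. Throughout, $\Lambda\subset\mathbb{Z}_+^{m+1}$ is an arbitrary infinite sequence of distinct non-zero multi-indices, and
\[ \tau_\n=fK_\n(\xi,\xi). \]

\begin{teo}\label{teo:1}
Let ${\mathcal N}(\sigma_0,\ldots,\sigma_m)$ be any Nikishin system, and suppose that \eqref{density} holds. Then $\liminf_{\n\in\Lambda}\tau_\n/|\n|>0$, and there is a bounded sequence of real numbers $\beta_\n$ such that
\[
\lim_{\n\in\Lambda}\;e^{\beta_\n(v-u)}\,\frac{K_\n(\xi+u/\tau_\n,\ \xi+v/\tau_\n)}{K_\n(\xi,\xi)}=S(u-v),
\]
uniformly for $u,v$ in compact subsets of $\mathbb{R}$. This remains true if $\sigma_1,\ldots,\sigma_m$ change arbitrarily with $\n$, the intervals being fixed.
\end{teo}

The components of $\n$ need not be ordered or comparable in size. The measures $\sigma_1,\ldots,\sigma_m$ may be singular or discrete, and so may $\sigma_0$ away from $\xi$. For $m=0$ the statement is that of \cite{ELS}.

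The exponential factor cancels in determinants, and we obtain

\begin{cor}\label{cor:1}
Assume \eqref{density}, and let $x_1,\ldots,x_N$ be distributed according to the Nikishin ensemble. For every $k\geq1$ and every continuous $F$ with compact support in $\mathbb{R}^k$,
\[
\lim_{\n\in\Lambda}\E\sum F\big(\tau_\n(x_{i_1}-\xi),\ldots,\tau_\n(x_{i_k}-\xi)\big)=\int_{\mathbb{R}^k}F(u)\det\big(S(u_i-u_j)\big)\,du,
\]
where the sum runs over $k$-tuples of distinct indices. In particular, the points $\tau_\n(x_i-\xi)$ converge in distribution to the sine process.
\end{cor}

The same scale describes the zeros of the multiple orthogonal polynomials.

\begin{cor}\label{cor:2}
Assume \eqref{density}, and label the zeros of $Q_\n$ so that $\cdots<x_{\n,-1}<\xi\leq x_{\n,0}<x_{\n,1}<\cdots$. Then, for each fixed $j\in\mathbb{Z}$,
\[ \lim_{\n\in\Lambda}\tau_\n(x_{\n,j+1}-x_{\n,j})=1. \]
\end{cor}

Thus the statement conjectured in \cite{ALS} for one measure holds for all Nikishin systems.

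These results come from a rigidity property which requires no hypothesis on the measures. In terms of the ensemble itself, it reads as follows.

\begin{teo}\label{teo:2}
Let ${\mathcal K}\subset\mathbb{C}\setminus\Delta_0$ be compact. There is a constant $C$, depending only on ${\mathcal K}$ and $\Delta_0,\ldots,\Delta_m$, such that for every Nikishin system on these intervals, every $\n$ and every $t\geq0$,
\[
\E\exp\Big(t\,\sup_{z\in{\mathcal K}}\Big|\log\Big|\frac{(z-x_1)\cdots(z-x_N)}{Q_\n(z)}\Big|\Big|\Big)\leq e^{C(1+t^2)}.
\]
\end{teo}

The starting point is the key idea of \cite{FL}. After division by a suitable Cauchy transform, ${\mathcal L}_\n$ becomes the space of another Nikishin system with a decreasing multi-index, and one can then descend from each interval to the next. This makes every Nikishin ensemble the first level of a Coulomb gas with positive density; for ordered multi-indices that representation is in \cite{Kui}. Consequently, $K_\n$ is an average of ordinary Christoffel--Darboux kernels with random varying weights.

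The main new step is Lemma \ref{lem:rigid}. It shows that, up to a constant factor, the logarithm of the random weight fluctuates by a bounded amount, whatever the measures are. The factor $1/2$ on which it depends has a counterpart in Aptekarev's fixed point method \cite{Apt}. To treat the varying weights, we adapt the canonical system argument of \cite{ELS} to orthogonal rational functions. For regular measures, universality for such functions was obtained in \cite{DL}.

\section{Proof of Theorem \ref{teo:2}}

We write $\osc_E h=\sup_E h-\inf_E h$, and $\Lip h$ for the Lipschitz constant. The first lemma is \cite[Theorem 1.3]{FL}. The location of the supports is part of the construction given in Sections 3 and 4 of that paper.

\begin{lemma}\label{lem:FL}
Given $\n$, there exist a permutation $\lambda$ of $(0,\ldots,m)$ with $n_{\lambda(0)}\geq\cdots\geq n_{\lambda(m)}$ and a Nikishin system $(r_{1,1},\ldots,r_{1,m})={\mathcal N}(\rho_1,\ldots,\rho_m)$, with $\rho_j$ supported in $\Delta_j$, such that every element of ${\mathcal L}_\n$ has the form
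\[ \Big(q_0+\sum_{k=1}^m q_k\widehat{r}_{1,k}\Big)\widehat{s}_{1,\lambda(0)},\qquad q_k\in\mathbb{R}[x],\quad \deg q_k<n_{\lambda(k)}. \]
Here $\widehat{s}_{1,0}\equiv1$.
\end{lemma}

We take the $\rho_j$ positive and define $r_{j,k}$ from them as $s_{j,k}$ was defined from the $\sigma_j$. Set
\[ \nu_j=n_{\lambda(j)},\qquad N_j=\nu_j+\cdots+\nu_m,\qquad g=|\widehat{s}_{1,\lambda(0)}|,\qquad \rho_0=g\sigma_0, \]
\[ {\mathcal M}_j=\Big\{q_j+\sum_{k>j}q_k\widehat{r}_{j+1,k}:\ \deg q_k<\nu_k\Big\}. \]
Comparing dimensions, ${\mathcal L}_\n=g{\mathcal M}_0$ on $\Delta_0$.

For $k>j$ and $i<\nu_k$, the difference between $x^i\widehat{r}_{j+1,k}(x)$ and $\int y^i(x-y)^{-1}dr_{j+1,k}(y)$ is a polynomial of degree less than $i$. Since $\nu_k\leq\nu_j$, it follows that
\begin{equation}\label{descent}
{\mathcal M}_j=\Big\{q(x)+\int\frac{\ell(y)\,d\rho_{j+1}(y)}{x-y}:\ \deg q<\nu_j,\ \ell\in{\mathcal M}_{j+1}\Big\}.
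\end{equation}
This is where the reordering is needed.

A {\it configuration} is a collection $X=(x^0,\ldots,x^m)$ with $x^j\in\Delta_j^{N_j}$. Put
\[ U_j^X(z)=\sum_{i=1}^{N_j}\log|z-x_i^j|,\qquad U_{-1}^X=U_{m+1}^X=0,\qquad w_X=e^{-U_1^X}. \]
Let $\E$ denote expectation for the probability measure on configurations proportional to
\begin{equation}\label{gas}
\prod_{j=0}^m V(x^j)^2\ \prod_{j=0}^{m-1}\prod_{i,k}\frac{1}{|x_i^j-x_k^{j+1}|}\ \prod_{j=0}^m d\rho_j^{\otimes N_j}(x^j).
\end{equation}
Given all the other levels, $x^j$ is the orthogonal polynomial ensemble of the measure
\[ \mu_j^X=\exp(-U_{j-1}^X-U_{j+1}^X)\,\rho_j. \]

\begin{lemma}\label{lem:mix}
The law of $x^0$ is the Nikishin ensemble of index $\n$. For $x,y\in\Delta_0$,
\begin{equation}\label{mix}
K_\n(x,y)=g(y)\,\E\big[K_N(x,y;w_X\rho_0)\,w_X(y)\big].
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi_j$ be the determinant formed with a basis of ${\mathcal M}_j$, so that $\Phi_m$ is a multiple of $V$. In $\Phi_j$ use the basis supplied by \eqref{descent}. Take the $N_{j+1}$ integrals out of the determinant and symmetrize in the variables of integration. The Cauchy--Vandermonde determinant, with columns $1,x,\ldots,x^{\nu_j-1}$ and $1/(x-y_k)$, equals $\pm V(x)V(y)/\prod_{i,k}(x_i-y_k)$. Therefore
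\[
\Phi_j(x)=c_jV(x)\int\frac{V(y)\,\Phi_{j+1}(y)}{\prod_{i,k}|x_i-y_k|}\,d\rho_{j+1}^{\otimes N_{j+1}}(y),\qquad x\in\Delta_j^{N_j},
\]
with $c_j\neq0$. We used that $x_i-y_k$ has constant sign. Iterating,
\begin{equation}\label{Phi}
\Phi(x^0)=c\,V(x^0)\int\prod_{i=1}^N g(x_i^0)\,w_X(x_i^0)\ d\omega(x^1,\ldots,x^m),
\end{equation}
where $c\ne0$ and $\omega$ is the product of the factors in \eqref{gas} that do not involve $x^0$. This proves the first assertion.

Let $Z_X=\int V^2\,d(w_X\rho_0)^{\otimes N}$. Then $Z=c\int Z_X\,d\omega$, and the law of $(x^1,\ldots,x^m)$ is $cZ^{-1}Z_X\,d\omega$. Insert \eqref{Phi} in \eqref{kernel}, and apply \eqref{kernel} with $m=0$ to the measure $w_X\rho_0$. The result is \eqref{mix}.
\end{proof}

Let $\pi_N(z;\mu)$ be the monic orthogonal polynomial of degree $N$ for $\mu$. The next lemma is due to Gonchar, Rakhmanov and Sorokin \cite{GRS}. We include the short proof.

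\begin{lemma}\label{lem:GRS}
There are monic polynomials $Q_{\n,0}=Q_\n,Q_{\n,1},\ldots,Q_{\n,m}$, where $Q_{\n,j}$ has degree $N_j$ and simple zeros in $\Delta_j$, such that
\[ Q_{\n,j}=\pi_{N_j}\Big(\,\cdot\,;\frac{|H_j|\,\rho_j}{|Q_{\n,j-1}Q_{\n,j+1}|}\Big),\qquad Q_{\n,-1}=Q_{\n,m+1}=1. \]
Here $H_0=1$, and for $j\geq1$ the function $H_j$ is the Cauchy transform of a non-zero measure of constant sign on $\Delta_{j-1}$.
\end{lemma}

\begin{proof}
Let $\Psi_0=Q_\n$ and $\Psi_{j+1}(z)=\int\Psi_j(x)(z-x)^{-1}d\rho_j(x)$. By \eqref{descent} and Fubini's theorem, $\Psi_j$ is orthogonal to ${\mathcal M}_j$ in $L^2(\rho_j)$ for every $j$. In particular, $\Psi_{j+1}={\mathcal O}(z^{-\nu_j-1})$ at infinity.

Suppose that $w$ is a real polynomial without zeros on $\Delta_j$ and that $\Psi_{j+1}/w$ is holomorphic off $\Delta_j$. Integrating $z^i\Psi_{j+1}/w$ around $\Delta_j$, we get
\begin{equation}\label{orth}
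\int x^i\,\Psi_j(x)\,\frac{d\rho_j(x)}{w(x)}=0,\qquad 0\leq i<\nu_j+\deg w.
\end{equation}
So $\Psi_j$ has at least $\nu_j+\deg w$ zeros on $\Delta_j$. Since $\Psi_0$ has $N_0$ zeros, induction shows that $\Psi_j$ has at most $N_j$ zeros off $\Delta_{j-1}$. On the other hand, ${\mathcal M}_j$ is a Chebyshev space of dimension $N_j$ on $\Delta_j$, so $\Psi_j$ changes sign there at least $N_j$ times.

Let $Q_{\n,j}$ be the monic polynomial with these $N_j$ zeros, and put $H_j=Q_{\n,j-1}\Psi_j/Q_{\n,j}$. This function does not vanish on $\Delta_j$, and \eqref{orth} with $w=Q_{\n,j+1}$ is the required orthogonality. Finally, $H_{j+1}={\mathcal O}(1/z)$. By Cauchy's formula, it is the Cauchy transform of $Q_{\n,j}\Psi_j\rho_j/Q_{\n,j+1}$, which has constant sign.
\end{proof}

We denote by $X^*$ the configuration whose level $j$ consists of the zeros of $Q_{\n,j}$.

We now need two estimates for ordinary orthogonal polynomials, with constants that do not depend on the measure. The variance bound used in the second one is well known, see \cite{PS} and \cite{BD}.

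\begin{lemma}\label{lem:OP}
Let $\mu$ be a finite positive measure with infinite support in an interval $\Delta$ of length $L$. Let $\delta>0$ and $\Omega=\{z\in\mathbb{C}:\dist(z,\Delta)\geq\delta\}$. There is a constant $C$, depending only on $L/\delta$, such that for all $N\geq0$:
\begin{itemize}
\item[a)] if $h$ is continuous on $\Delta$, then
\[ \osc_\Omega\log\Big|\frac{\pi_N(z;e^h\mu)}{\pi_N(z;\mu)}\Big|\leq\frac12\osc_\Delta h+C, \]
and the same bound holds for the supremum of the absolute value on $\Omega$;
\item[b)] if $x_1,\ldots,x_N$ is the orthogonal polynomial ensemble of $\mu$ and $U(z)=\sum_i\log|z-x_i|$, then
\[ \E\exp\Big(t\,\big|U(z)-\log|\pi_N(z;\mu)|\big|\Big)\leq e^{C(1+t^2)},\qquad z\in\Omega,\quad t\geq0. \]
\end{itemize}
\end{lemma}

\begin{proof}
We may assume $N\geq1$. Norms are taken in $L^2(\mu)$. The extremal property of $\pi_N$ gives $a_N:=\|\pi_N\|/\|\pi_{N-1}\|\leq L/2$. Write $\pi_{N-1}/\pi_N=\sum_k\gamma_k/(z-\zeta_k)$, where $\zeta_k\in\Delta$, $\gamma_k>0$ and $\sum_k\gamma_k=1$. By the Christoffel--Darboux formula,
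\begin{equation}\label{CD}
1\leq\frac{\|\pi_N\|^2K_{N+1}(z,\overline z;\mu)}{|\pi_N(z)|^2}=1+a_N^2\sum_k\frac{\gamma_k}{|z-\zeta_k|^2}\leq1+\frac{L^2}{4\delta^2},\qquad z\in\Omega.
\end{equation}

Now $K_{N+1}(z,\overline z;\mu)$ is the maximum of $|p(z)|^2/\|p\|^2$ over $\deg p\leq N$. When $\mu$ is replaced by $e^h\mu$, it is multiplied by a factor between $e^{-\max h}$ and $e^{-\min h}$. Apply \eqref{CD} to both measures. The norms do not depend on $z$, and the first part of a) follows. The second part holds because the logarithm in a) tends to $0$ at infinity.

For b), let $F$ be a real Lipschitz function on $\Delta$ and $T=\sum_iF(x_i)$. The Christoffel--Darboux formula gives $\iint(x-y)^2K_N^2\,d\mu\,d\mu=2a_N^2$. Hence
\[ \operatorname{Var}T=\frac12\iint(F(x)-F(y))^2K_N(x,y;\mu)^2\,d\mu(x)\,d\mu(y)\leq\frac{L^2}{4}(\Lip F)^2. \]
The second derivative of $t\mapsto\log\E e^{tT}$ is the variance of $T$ in the ensemble of $e^{tF}\mu$, so it obeys the same bound. Taking $F(x)=\log|z-x|$, we obtain
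\begin{equation}\label{subg}
0\leq\log\E\,e^{t(U(z)-\E U(z))}\leq\frac{t^2L^2}{8\delta^2},\qquad t\in\mathbb{R}.
\end{equation}

It remains to locate the mean. We have the classical identity
\[ \E\,e^{2U(z)}=\|\pi_N\|^2K_{N+1}(z,\overline z;\mu), \]
which is \eqref{kernel} for $m=0$ and $N+1$ points. Together with \eqref{CD} and the case $t=2$ of \eqref{subg}, it yields $\big|\E U(z)-\log|\pi_N(z)|\big|\leq C$. Now b) follows from \eqref{subg}.
\end{proof}

Fix a non-empty compact set ${\mathcal K}\subset\mathbb{C}\setminus\Delta_0$. With $\Delta_{m+1}=\emptyset$, put $E_0={\mathcal K}\cup\Delta_1$ and $E_j=\Delta_{j-1}\cup\Delta_{j+1}$ for $j\geq1$. Choose $\delta>0$ with $\dist(E_j,\Delta_j)\geq3\delta$ for all $j$, and let $G_j$ be the closed $\delta$-neighborhood of $E_j$ in $\mathbb{C}$. In the rest of this section, $C$ denotes constants depending only on ${\mathcal K}$ and the intervals.

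For a configuration $X$, define
\[ P_j^X=\pi_{N_j}(\,\cdot\,;\mu_j^X),\qquad \eta(X)=\max_{0\leq j\leq m}\ \sup_{G_j}\big|U_j^X-\log|P_j^X|\big|. \]
Thus $\eta(X)$ measures how far each level is from what its two neighbors predict.

\begin{lemma}\label{lem:rigid}
The following hold.
\begin{itemize}
\item[a)] $\E\,e^{t\eta(X)}\leq e^{C(1+t^2)}$ for all $t\geq0$.
\item[b)] For any two configurations $X,X'$ and every $j$,
\[ \osc_{G_j}\big(U_j^X-U_j^{X'}\big)\leq C\big(1+\eta(X)+\eta(X')\big). \]
\item[c)] $\eta(X^*)\leq C$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $u=U_j^X-\log|P_j^X|$ is harmonic off $\Delta_j$. By the mean value property, $\sup_{G_j}|u|$ is at most $C$ times the area average of $|u|$ over the $2\delta$-neighborhood of $E_j$. At each point of that neighborhood, apply Lemma \ref{lem:OP} b) conditionally on the other levels. Jensen's inequality then bounds $\E\exp(t\sup_{G_j}|u|)$ by $e^{C(1+t^2)}$. Summing over $j$ gives a).

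For b), let $D_j$ be the oscillation in question and set $D_{-1}=D_{m+1}=0$. Since $\Delta_j$ is contained in $G_{j-1}$ and in $G_{j+1}$, the logarithm of $d\mu_j^X/d\mu_j^{X'}$ has oscillation at most $D_{j-1}+D_{j+1}$ on $\Delta_j$. By Lemma \ref{lem:OP} a),
\[ D_j\leq\frac{D_{j-1}+D_{j+1}}{2}+B,\qquad B=C+2\eta(X)+2\eta(X'). \]
This says that the sequence $D_j-B(j+1)(m+1-j)$ is convex for $-1\leq j\leq m+1$. It vanishes at both ends, so it is non-positive. This proves b).

Finally, by Lemma \ref{lem:GRS}, $Q_{\n,j}$ and $P_j^{X^*}$ are orthogonal with respect to measures that differ by the factor $|H_j|$. The logarithmic derivative of the Cauchy transform of a measure of constant sign on $\Delta_{j-1}$ is bounded on $\Delta_j$ by $1/\dist(\Delta_{j-1},\Delta_j)$. Hence $\osc_{\Delta_j}\log|H_j|\leq C$, and c) follows from Lemma \ref{lem:OP} a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:2}]
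Since $H_0=1$, we have $Q_\n=P_0^{X^*}$. By Lemma \ref{lem:OP} a) and Lemma \ref{lem:rigid} b), c),
\[
\sup_{\mathcal K}\big|U_0^X-\log|Q_\n|\big|\leq\eta(X)+\frac12\osc_{\Delta_0}\big(U_1^X-U_1^{X^*}\big)+C\leq C(1+\eta(X)).
\]
Now use Lemma \ref{lem:mix} and Lemma \ref{lem:rigid} a).
\end{proof}

\section{Proof of Theorem \ref{teo:1} and Corollaries \ref{cor:1}--\ref{cor:2}}

The remaining ingredient concerns rational functions with prescribed real poles. Let $q_l$, $l\geq1$, be real polynomials whose zeros are real and at distance at least $\delta$ from $\Delta_0$. Let $d_l$ be integers with $d_l>\deg q_l$ and $d_l-\deg q_l\to\infty$. For a real Lipschitz function $h$ on $\Delta_0$, put
\[ k_l^h(z,w)=\frac{K_{d_l}(z,w;e^h\sigma_0/q_l^2)}{q_l(z)\,q_l(w)}. \]
This is the reproducing kernel of $\{p/q_l:\deg p<d_l\}$ in $L^2(e^h\sigma_0)$. We write $k_l^0$ for the case $h=0$.

\begin{lemma}\label{lem:local}
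Assume \eqref{density}, and set $t_l=fk_l^0(\xi,\xi)$. Then $t_l\geq c\,(d_l-\deg q_l)$ for some $c>0$. Moreover, for each $A>0$,
\[
\lim_{l\to\infty}\frac{k_l^h(\xi+u/t_l,\ \xi+v/t_l)}{k_l^0(\xi,\xi)}=S(u-v),
\]
uniformly for $u,v$ in compact subsets of $\mathbb{C}$ and for all $h$ with $h(\xi)=0$ and $\Lip h\leq A$.
\end{lemma}

We postpone the proof to Section 4 and first deduce the main results.

\begin{proof}[Proof of Theorem \ref{teo:1}]
Let $y_1<\cdots<y_{N_1}$ be the zeros of $Q_{\n,1}$, and put
\[ q_\n(x)=\prod_{1\leq i\leq N_1/2}(x-y_{2i}), \]
with $q_\n=1$ if there are no such factors. Then $N-\deg q_\n\geq N/2$. We apply Lemma \ref{lem:local} along $\Lambda$ with these polynomials and with dimensions $d=N$. We write $k_\n^h$ and $t_\n$ accordingly.

For each configuration $X$, define $h_X$ on $\Delta_0$ by
\[ g\,w_X\,q_\n^2=c_X\,e^{h_X},\qquad h_X(\xi)=0, \]
where $c_X>0$ is a constant. Its derivative is
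\[ h_X'=(\log g)'-\big(U_1^X-U_1^{X^*}\big)'-\sum_{i=1}^{N_1}\frac{(-1)^{i+1}}{x-y_i}. \]
The first term is bounded by $1/\dist(\Delta_0,\Delta_1)$, because $g$ is either $1$ or the modulus of the Cauchy transform of a measure of constant sign on $\Delta_1$. The last term is an alternating sum of monotone terms of one sign, so it has the same bound. The function in the middle term is harmonic in the $\delta$-neighborhood of $\Delta_0$. The gradient estimate for harmonic functions and Lemma \ref{lem:rigid} b), c) therefore give
\begin{equation}\label{lip}
\Lip h_X\leq C(1+\eta(X)).
\end{equation}

Since $w_X\rho_0=c_Xe^{h_X}\sigma_0/q_\n^2$, formula \eqref{mix} becomes
\begin{equation}\label{mix2}
\frac{q_\n(y)}{q_\n(x)}\,K_\n(x,y)=\E\big[k_\n^{h_X}(x,y)\,e^{h_X(y)}\big].
\end{equation}
Take $x=\xi+u/t_\n$ and $y=\xi+v/t_\n$, with $u,v$ in a compact real set. By \eqref{density}, $\xi$ is interior to $\Delta_0$, so $x,y\in\Delta_0$ when $|\n|$ is large. Divide \eqref{mix2} by $k_\n^0(\xi,\xi)$ and fix $R>0$.

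On the event $\eta(X)\leq R$, the integrand tends to $S(u-v)$ uniformly in $X,u,v$. This follows from \eqref{lip} and Lemma \ref{lem:local}.

On the complementary event we use the extremal property of reproducing kernels and the Cauchy--Schwarz inequality. They give
\[
\frac{|k_\n^{h_X}(x,y)|\,e^{h_X(y)}}{k_\n^0(\xi,\xi)}\leq e^{2\max|h_X|}\,\frac{\sqrt{k_\n^0(x,x)\,k_\n^0(y,y)}}{k_\n^0(\xi,\xi)}\leq2e^{C(1+\eta(X))}
\]
for large $|\n|$. By Lemma \ref{lem:rigid} a), the probability of this event and its contribution to the expectation are ${\mathcal O}(e^{-R})$, uniformly in $\n$. Letting $R\to\infty$, we conclude that
\begin{equation}\label{almost}
\lim_{\n\in\Lambda}\frac{q_\n(y)}{q_\n(x)}\,\frac{K_\n(x,y)}{k_\n^0(\xi,\xi)}=S(u-v),
\end{equation}
locally uniformly in $u,v\in\mathbb{R}$.

The case $u=v=0$ shows that $\tau_\n/t_\n\to1$. Hence $\liminf\tau_\n/N>0$, and we may replace $t_\n$ by $\tau_\n$ in the definition of $x$ and $y$. The first two derivatives of $\log|q_\n|$ are ${\mathcal O}(N)$ on $\Delta_0$. Thus
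\[ \log\frac{q_\n(y)}{q_\n(x)}=\beta_\n(v-u)+{\mathcal O}(N/\tau_\n^2),\qquad \beta_\n=\frac{q_\n'(\xi)}{\tau_\n\,q_\n(\xi)}={\mathcal O}(1). \]
Substituting in \eqref{almost} gives the stated limit. No constant in the argument depends on $\sigma_1,\ldots,\sigma_m$, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1}]
The expectation is the integral of $F$ against
\[ \det\Big(\frac{K_\n(\xi+u_i/\tau_\n,\ \xi+u_j/\tau_\n)}{K_\n(\xi,\xi)}\Big)\prod_{i=1}^k\frac{\tau_\n}{f}\,d\sigma_0(\xi+u_i/\tau_\n). \]
By Theorem \ref{teo:1}, the determinant converges locally uniformly to $\det(S(u_i-u_j))$. By \eqref{density}, each of the rescaled measures converges vaguely to Lebesgue measure. Convergence in distribution follows because the sine process is determined by its correlation functions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:2}]
We use the argument of Freud and Levin, see \cite{LL}. By Lemma \ref{lem:GRS}, $Q_\n=\pi_N(\,\cdot\,;\mu)$ with $\mu=w_{X^*}\rho_0$. Put $h=h_{X^*}$. Then $\Lip h\leq C$ by \eqref{lip}, and $K_N(x,y;\mu)$ is a constant multiple of $q_\n(x)q_\n(y)k_\n^h(x,y)$. Recall also that $\tau_\n/t_\n\to1$.

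We claim that $\tau_\n(x_{\n,0}-\xi)\leq2$ for large $|\n|$. This is clear if $Q_\n(\xi)=0$. Otherwise, by Lemma \ref{lem:local}, $K_N(\,\cdot\,,\xi;\mu)$ vanishes at a point $x'\in(\xi,\xi+2/\tau_\n)$. The Christoffel--Darboux formula shows that $\pi_{N-1}/\pi_N$ takes the same finite value at $\xi$ and at $x'$. This quotient decreases strictly between its poles, so $Q_\n$ vanishes between the two points. The claim follows.

Lemma \ref{lem:local} now gives
\[ \lim_{\n\in\Lambda}\frac{k_\n^h(x_{\n,0}+z/\tau_\n,\ x_{\n,0})}{k_\n^0(\xi,\xi)}=S(z), \]
locally uniformly in $z\in\mathbb{C}$. But $K_N(x,x_{\n,0};\mu)$ is a non-zero multiple of $Q_\n(x)/(x-x_{\n,0})$. By Hurwitz's theorem, $\tau_\n(x_{\n,j}-x_{\n,0})\to j$ for every $j$.
\end{proof}

\begin{rem}
Parts a) and b) of Lemma \ref{lem:rigid} hold for the gas \eqref{gas} with arbitrary particle numbers $N_0,\ldots,N_m$. Suppose that $2N_j-N_{j-1}-N_{j+1}\to\infty$ for some $j$, where $N_{-1}=N_{m+1}=0$, and that $\rho_j$ is fixed and satisfies \eqref{density} at $\xi$. Then level $j$, suitably rescaled at $\xi$, converges in distribution to the sine process.

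Indeed, by part a) there is a configuration $X'$ with $\eta(X')\leq C$. Form $q$ from every second point of its levels $j-1$ and $j+1$. As in \eqref{lip}, $\mu_j^X$ is a multiple of $e^h\rho_j/q^2$ with $\Lip h\leq C(1+\eta(X))$. So Lemma \ref{lem:local} applies to the conditional law of $x^j$, outside an event of arbitrarily small probability. The case $m=1$, $N_0=N_1$ is the Cauchy two-matrix model, with general fixed measures on disjoint compact intervals.
\end{rem}

\section{Proof of Lemma \ref{lem:local}}

We use de Branges's uniqueness theorem in the following form, see \cite{dB} and \cite[Chapters 3 and 5]{Rem}. Let
\[ J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}, \]
and let $\HH(t)$, $t\geq0$, be a measurable function whose values are real symmetric non-negative $2\times2$ matrices of trace one. For $\im z>0$, the solutions of $Y'=zJ\HH Y$ with $\int_0^\infty Y^*\HH Y\,dt<\infty$ form a one-dimensional space. The initial values $Y(0)$ of these solutions, given for all such $z$, determine $\HH$ almost everywhere.

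For $\HH=I/2$, the solution in question is $e^{izt/2}(i,1)^T$. Consequently:
\begin{equation}\label{dB}
\begin{minipage}{0.8\textwidth}
if, for every $z$ with $\im z>0$, the solution with $Y(0)=(i,1)^T$ satisfies $\int_0^\infty Y^*\HH Y\,dt<\infty$, then $\HH=I/2$ almost everywhere.
\end{minipage}
\end{equation}

After a translation, and after multiplying $\sigma_0$ by a constant, we may assume that $\xi=0$ and $f=1/\pi$. It suffices to prove the limit for an arbitrary sequence $h=h_l$ with $h_l(0)=0$ and $\Lip h_l\leq A$. We mostly omit the index $l$, and write
\[ \mu=e^h\sigma_0,\qquad k=k_l^h,\qquad \tau=k(0,0)/\pi. \]
Constants may now depend on $\sigma_0$ and $A$.

\medskip
{\bf First step. The rescaled measure.}
By \eqref{density}, $\mu([-r,r])\leq Cr$ for all $r>0$. Let $L$ be the length of $\Delta_0$, and let $s$ be the largest odd integer not exceeding $d_l-\deg q_l$. With $T_s$ the Chebyshev polynomial, consider
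\[ p(x)=\frac{T_s(x/L)}{s\,x/L}. \]
It has degree $s-1$, so it belongs to the space reproduced by $k$. Moreover, $|p(0)|=1$ and $|p(x)|\leq\min(1,L/(s|x|))$ on $\Delta_0$. Hence $\int p^2d\mu\leq C/s$ and
\begin{equation}\label{lower}
k(0,0)\geq c\,(d_l-\deg q_l).
\end{equation}
This proves the first assertion of the lemma, and shows that $\tau\to\infty$.

Put $\widetilde\mu(B)=\tau\mu(B/\tau)$ for Borel sets $B$. By \eqref{density}, $\widetilde\mu$ converges vaguely to $du/\pi$, and $\widetilde\mu([-r,r])\leq Cr$. Let
\[ W(z)=\int\frac{d\mu(x)}{x-z},\qquad \gamma=\operatorname{Re}W(i/\tau). \]
For $\im z>0$ we obtain
\begin{equation}\label{Weyl}
W(z/\tau)-\gamma=\int\Big(\frac1{u-z}-\frac{u}{1+u^2}\Big)d\widetilde\mu(u)\longrightarrow i.
\end{equation}
The passage to the limit is justified because the integrand is ${\mathcal O}(u^{-2})$ at infinity.

\medskip
{\bf Second step. A discrete canonical system.}
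Let $y_1,y_2,\ldots$ be the zeros of $q_l$, repeated according to multiplicity. For $n\geq0$ define
\[ {\mathcal R}_n=\Big\{p(x)\Big/\prod_{i\leq\min(n,\deg q_l)}(x-y_i):\ \deg p\leq n\Big\}. \]
These spaces increase with $n$, and $\dim{\mathcal R}_n=n+1$. Choose real functions $\varphi_n\in{\mathcal R}_n$ orthonormal in $L^2(\mu)$. Then
\[ k(z,w)=\sum_{n<d_l}\varphi_n(z)\varphi_n(w). \]
The union of the ${\mathcal R}_n$ contains all polynomials. So the estimate of the first step, with $s\to\infty$, gives $\sum_n\varphi_n(0)^2=\infty$.

For $z$ different from the poles, let
\[ (R_z\varphi)(x)=\frac{\varphi(x)-\varphi(z)}{x-z}. \]
Each ${\mathcal R}_n$ is invariant under $R_z$, and $R_z=R_0+zR_zR_0$. Define
\[ \psi_n(z)=\int R_z\varphi_n\,d\mu+\gamma\varphi_n(z),\qquad a_n=\varphi_n(0),\qquad b_n=\psi_n(0). \]
We have $(W(z)-\gamma)\varphi_n(z)+\psi_n(z)=\int\varphi_n(x)(x-z)^{-1}d\mu(x)$. Bessel's inequality gives
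\begin{equation}\label{Bessel}
\sum_{n\geq0}\big|(W(z)-\gamma)\varphi_n(z)+\psi_n(z)\big|^2\leq\frac{\im W(z)}{\im z},\qquad\im z>0.
\end{equation}

Write $R_0\varphi_n=\sum_{j\leq n}c_{n,j}\varphi_j$. The diagonal entries $c_{n,n}$ are eigenvalues of $R_0$. An eigenfunction with eigenvalue $c$ is a multiple of $1/(1-cx)$, so $c=0$ or $1/c$ is a zero of $q_l$. Therefore $|c_{n,n}|\leq1/\delta$.

For $j<n$, the function $R_0\varphi_j$ is orthogonal to $\varphi_n$. Also,
\[ \varphi_jR_0\varphi_n-\varphi_nR_0\varphi_j=a_jR_0\varphi_n-a_nR_0\varphi_j. \]
Integrating this identity, we find $c_{n,j}=a_jb_n-a_nb_j$.

Fix $\alpha=(\alpha_1,\alpha_2)^T\in\mathbb{C}^2$ and put $\chi_n=\alpha_1\varphi_n+\alpha_2\psi_n$. From $\varphi_n(z)=a_n+z(R_0\varphi_n)(z)$ and $R_z=R_0+zR_zR_0$, we get
\[ (1-c_{n,n}z)\chi_n(z)=\alpha_1a_n+\alpha_2b_n+z\sum_{j<n}(a_jb_n-a_nb_j)\chi_j(z). \]
Introduce $e_n=(a_n,b_n)^T$ and $Y_n(z)=\alpha+z\sum_{j<n}\chi_j(z)Je_j$. The last equation becomes
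\begin{equation}\label{discrete}
(1-c_{n,n}z)\chi_n(z)=e_n^TY_n(z),\qquad Y_{n+1}=Y_n+\frac{z}{1-c_{n,n}z}\,Je_ne_n^TY_n.
\end{equation}

\medskip
{\bf Third step. Passage to the limit.}
Divide $[0,\infty)$ into consecutive intervals $I_0,I_1,\ldots$ of lengths $|e_n|^2/\tau$. Their total length is infinite because $\sum a_n^2=\infty$. On $I_n$ set
\[ \HH_l(t)=\frac{e_ne_n^T}{|e_n|^2},\qquad \varepsilon_l(t)=\frac{c_{n,n}}{\tau}. \]
If $e_n=0$, then $I_n$ is empty and $\chi_n\equiv0$, so such indices play no role. Notice that $\varepsilon_l\to0$ uniformly.

Let $Y(t,z)$ solve
\begin{equation}\label{system}
Y'=\frac{z}{1-\varepsilon_l(t)z}\,J\HH_l(t)\,Y,\qquad Y(0)=\alpha.
\end{equation}
Since $e_n^TJe_n=0$, the function $e_n^TY$ is constant on $I_n$. By \eqref{discrete}, $Y$ equals $Y_n(z/\tau)$ at the left end of $I_n$. Hence
\begin{equation}\label{energy}
\int_{I_n}\frac{Y(t,z)^T\HH_l(t)\,Y(t,w)}{(1-\varepsilon_l(t)z)(1-\varepsilon_l(t)w)}\,dt=\frac1\tau\,\chi_n(z/\tau)\,\chi_n(w/\tau).
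\end{equation}
In the same way, the integral of $Y^*\HH_lY/|1-\varepsilon_lz|^2$ over $I_n$ equals $|\chi_n(z/\tau)|^2/\tau$.

Consider a subsequence along which $\HH_l$ converges weak-$*$ in $L^\infty$ to some $\HH$. The limit is again non-negative with trace one. By Gronwall's inequality, the solutions of \eqref{system} with convergent initial values are bounded and equicontinuous on compact sets of $(t,z)$. They therefore converge locally uniformly to the corresponding solution of $Y'=zJ\HH Y$.

Fix $z$ with $\im z>0$ and take $\alpha=(W(z/\tau)-\gamma,\,1)^T$. By \eqref{Weyl}, $\alpha\to(i,1)^T$. By \eqref{Bessel},
\[ \int_0^\infty\frac{Y^*\HH_lY}{|1-\varepsilon_lz|^2}\,dt\leq\frac{\im W(z/\tau)}{\im z}\longrightarrow\frac1{\im z}. \]
Passing to the limit on each bounded interval, we see that $\HH$ satisfies the hypothesis of \eqref{dB}. Thus $\HH=I/2$, and the whole sequence $\HH_l$ converges weak-$*$ to $I/2$.

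Let $\theta_l$ be the total length of the intervals $I_n$ with $n<d_l$. Then
\[ \int_0^{\theta_l}(\HH_l)_{11}\,dt=\frac{k(0,0)}{\tau}=\pi. \]
Since $\int_0^t(\HH_l)_{11}\to t/2$ for each $t$, it follows that $\theta_l\to2\pi$.

Now take $\alpha=(1,0)^T$, so that $\chi_n=\varphi_n$. The limit solution is $(\cos(zt/2),\sin(zt/2))^T$. Summing \eqref{energy} over $n<d_l$, we obtain
\begin{equation}\label{sine}
\frac{k(z/\tau,\,w/\tau)}{k(0,0)}\longrightarrow\frac1{2\pi}\int_0^{2\pi}\cos\frac{(z-w)t}{2}\,dt=S(z-w),
\end{equation}
locally uniformly in $z,w\in\mathbb{C}$.

\medskip
{\bf Fourth step. The scale does not depend on $h$.}
It remains to show that $k_l^h(0,0)/k_l^0(0,0)\to1$. We argue as is usual with Nevai's condition, see \cite{BLS}. Consider the probability measure
\[ \frac{k(x,0)^2\,d\mu(x)}{k(0,0)}. \]
By \eqref{sine} and the vague convergence of $\widetilde\mu$, its mass on $[-R/\tau,R/\tau]$ tends to $\int_{-R}^RS^2du$. Since $\int_{\mathbb{R}}S^2du=1$ and $\tau\to\infty$, these measures converge weakly to the unit mass at $0$.

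We have $h(0)=0$ and $\Lip h\leq A$, so the integral of $e^{-h}$ against them tends to $1$. Using $k(\,\cdot\,,0)$ as a test function in the extremal problem for $k_l^0$, we get
\[ \frac1{k_l^0(0,0)}\leq\frac{\int k(x,0)^2e^{-h(x)}d\mu(x)}{k(0,0)^2}=\frac{1+o(1)}{k_l^h(0,0)}. \]
Relation \eqref{sine} also holds for $h=0$, so the same argument with the two measures exchanged gives the reverse inequality. Hence $t_l/\tau\to1$, and the lemma follows from \eqref{sine}. \qed

\end{document}
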